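# The Read–Shockley law in every dimension, with its exact constant

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lauteri and Luckhaus proved that a grain boundary of small angle $\theta$ has energy of order $\theta|\log\theta|$ in a planar nonlinear elastic model with arbitrary dislocations. They left the three-dimensional case open. We prove their compactness theorem and energy bounds in every dimension. We also determine the exact coefficient of $\theta|\log\theta|$ for every lattice, boundary orientation and elasticity tensor. No assumption is made on the shape or separation of the dislocations.

## 1. Introduction

### The model

Let $n\ge2$. We identify a matrix field $A$, row by row, with an $\mathbb R^n$-valued 1-form, so $dA$ is its curl. Fix $\lambda,\kappa,\tau>0$. The admissible Burgers vectors form a closed set $\mathcal B=-\mathcal B$ which contains $0$, spans $\mathbb R^n$, and is contained in
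$$\mathcal B_\tau=\{0\}\cup\{b:|b|\ge\tau\}.$$
The main examples are $\mathcal B_\tau$ itself and lattices of full rank.

The energy density $W$ is continuous, comparable to $\operatorname{dist}^2(\cdot,SO(n))$, and $C^2$ near $SO(n)$, with $D^2W$ Lipschitz on $SO(n)$. The last condition is automatic if $W$ is invariant under left rotations, as in [LL], or right rotations, as in [FGS]. For $R\in SO(n)$ write
$$Q_R(X)=\tfrac12D^2W(R)[X,X]=|\mathsf S_R\operatorname{sym}(R^TX)|^2 .$$
Here $\mathsf S_R$ is a positive definite operator on symmetric matrices, Lipschitz in $R$.

An *$\varepsilon$-configuration* in an open set $\Omega$ consists of a closed set $S\subset\overline\Omega$, with *core* $K=\{\operatorname{dist}(\cdot,S)\le\lambda\varepsilon\}$, and a field $A\in L^2_{\rm loc}(\Omega\setminus K)$. We require that $dA=0$ in $\Omega\setminus K$, and that the circulation of $A$ (defined by mollification) around every simple closed polygon in $\Omega\setminus K$ lies in $\varepsilon\mathcal B$. Values in the core play no role, and we set $A=I$ there. The energy is the measure
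$$E_\varepsilon(V)=\int_{V\setminus K}W(A)\,dx+\kappa|V\cap K| .$$
The functional of [LL] is $\mathcal F_\varepsilon=E_\varepsilon/\tau$, with $n=2$, $W=\operatorname{dist}^2$, $\mathcal B=\mathcal B_\tau$ and $\kappa=\tau/\lambda^2$.

### Previous results

Read and Shockley [RS] computed the energy of prescribed periodic dislocation walls in linear elasticity. For $n=2$, Lauteri and Luckhaus [LL] proved upper and lower bounds of order $\varepsilon\theta|\log\theta|$ without any ansatz. They also proved compactness of suitable competitors in the class of pure-jump rotation fields.

The strongest result I know for this model is due to Fortuna, Garroni and Spadaro [FGS]. For $n=2$ and lattice Burgers vectors, they prove compactness and $\Gamma$-convergence to an interfacial energy. Its density lies between $C_1\theta|\log\theta|$ and $C_2\theta(1+|\log\theta|)$, with unmatched constants.

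Scardia and Tolotti [ST] give an explicit upper bound for general planar lattices. Corica and Spadaro [CS] extend the planar scaling law to two wells. The law has also been studied in a lattice model [GiT] and a pair-interaction model [GrT]. In three dimensions, line-tension limits are known under diluteness assumptions on the dislocations [CGO, GMS].

### New results

For orthonormal $e,e'$ put $\omega=e\wedge e'$ and $\xi(s)=e\cos s+e'\sin s$. The prelogarithmic energy of a straight dislocation with Burgers vector $b$ and normal plane $\omega$ is
$$\psi_R(b,\omega)=\frac1{4\pi^2}\int_0^{2\pi}\min_{a\in\mathbb R^n}Q_R\big(b\otimes\xi'(s)+a\otimes\xi(s)\big)\,ds .$$
It is comparable to $|b|^2$. For an $\mathbb R^n$-valued 2-covector $Z$ let
$$g_R(Z)=\inf\Big\{\sum_i s_i\psi_R(b_i,\omega_i):\ Z=\sum_i s_i\,b_i\otimes\omega_i,\ s_i\ge0,\ b_i\in\mathcal B\Big\}.$$
This relaxed self-energy is of the kind used in [GLP, FG]. It is a norm, and $g_{R'}\le(1+C|R-R'|)g_R$. For rotations $R^\pm$ and a unit vector $\nu$ set
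$$\theta=|R^+-R^-|,\qquad \gamma=g_{R^-}\big(\nu\wedge(R^+-R^-)\big).$$
Then $\gamma$ is comparable to $\theta$.

**Theorem A.** *Let $n\ge2$ and let $\Omega$ be bounded. Consider $\varepsilon$-configurations $A_\varepsilon$ with $\varepsilon\to0$ and $\sup E_\varepsilon(\Omega)/\varepsilon<\infty$. Along a subsequence, $A_\varepsilon\to A$ in $L^2(\Omega)$ and $E_\varepsilon/\varepsilon$ converges weakly\* to a measure $\mathfrak e$. Evaluate $\theta,\gamma$ at the traces and normal of $A$ on its jump set $J$. Then:*

1. *$A\in BV(\Omega;SO(n))$, and $DA$ consists only of its jump part.*
2. *$\mathfrak e\ge c\,\theta(1+|\log\theta|)\,\mathcal H^{n-1}\llcorner J$.*
3. *For every $\eta\in(0,1)$, $\ \mathfrak e\ge\big((1-\eta)\gamma\log\frac1\theta-C_\eta\theta\big)\mathcal H^{n-1}\llcorner J$.*

*The constants do not depend on $\Omega$ or on the sequence.*

**Theorem B.** *Let $\mathcal B$ be a lattice and $\eta\in(0,1)$. There is $C_\eta$ such that, for all $R^\pm,\nu$, there are $\varepsilon$-configurations in $\mathbb R^n$ equal to $R^\pm$ on $\{\pm x\cdot\nu>0\}$ outside a slab of width $O(\varepsilon)$, with energy per unit area at most*
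$$\varepsilon\big((1+\eta)\gamma\log\tfrac1\theta+C_\eta\theta\big).$$

Let $Q_\nu$ be a centred unit cube with a face normal to $\nu$. Define $\Phi(R^-,R^+,\nu)$ as the infimum of $\liminf E_\varepsilon(Q_\nu)/\varepsilon$ over sequences converging in $L^1$ to $R^\pm$ on $\{\pm x\cdot\nu>0\}$. In the setting of [FGS], this is their interfacial density.

**Corollary C.**

1. *For every $n\ge2$ and every lattice, uniformly in the orientations,*
$$\Phi(R^-,R^+,\nu)=(1+o(1))\,\gamma\,|\log\theta|\qquad(\theta\to0).$$
2. *Let $\mathcal B$ be a lattice or $\mathcal B_\tau$. Prescribe $A=R^\pm$ in fixed neighbourhoods of two opposite faces of $(-L,L)^n$. As $\varepsilon\to0$, the infimum of the energy is comparable to $\varepsilon L^{n-1}\theta(1+|\log\theta|)$.*
3. *In the planar problem of [LL], with boundary rotations through $\pm\alpha$, both the lower and the upper limit of $\varepsilon^{-1}\inf\mathcal F_\varepsilon$ as $\varepsilon\to0$ are*
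$$\Big(\frac1\pi+o(1)\Big)L\,\alpha|\log\alpha|\qquad(\alpha\to0).$$

Theorem A(1,2) and Corollary C(2) settle the three-dimensional problem posed in [LL]. To my knowledge, the exact constant is new for this model even when $n=2$. We do not identify the term of order $\theta$, and we do not prove a full $\Gamma$-convergence theorem for $n\ge3$.

**Examples.** If $W=\operatorname{dist}^2$, then $\psi_R=|b|^2/4\pi$. If also $\mathcal B=\tau\mathbb Z^n$, the inequality $|b|^2\ge\tau\sum_a|b_a|$ gives
$$\gamma=\frac\tau{4\pi}\sum_{a=1}^n\big|(I-\nu\otimes\nu)(R^+-R^-)^Te_a\big| .$$
For isotropic elasticity with shear modulus $\mu_0$ and Poisson ratio $\nu_0$, one finds $\psi_I=\frac{\mu_0}{4\pi}\big(|b_{\rm screw}|^2+|b_{\rm edge}|^2/(1-\nu_0)\big)$. For the planar square lattice and a boundary of inclination $\varphi$, this gives the coefficient $\frac{\mu_0\tau}{4\pi(1-\nu_0)}(|\cos\varphi|+|\sin\varphi|)$ per unit angle found in [RS].

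### Method

We do not use the ball construction or the foliation lemma of [LL]. Section 3 shows that a $p$-th power of the coarse-grained dislocation density, with $p<1$, is summable over all dyadic scales. Section 4 deduces that at most places and scales one sees a single straight dislocation. Section 5 converts this into a sharp energy bound per scale. Section 6 relates the length scale $2^k\varepsilon$ to the variation of the limit field truncated at angle $2^{-k}$. Summing over $k$ produces the logarithm.

Averaging over grids goes back to the Federer–Fleming deformation theorem. Selecting good scales through a monotone mass is an idea used by Conti, Garroni and Müller [CGM]. The frequency splitting in Section 6 is a paraproduct argument.

## 2. Regularization

In Sections 2–5 we rescale so that $\varepsilon=1$. Let $C_0=n+3+2\lambda$, and let $U$ be a ball whose $C_0$-neighbourhood lies in the domain. Let $E$ be the energy of that neighbourhood and $w(x)$ the energy of $B(x,C_0)$. Thus $\int_Uw\le CE$.

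Fix $\eta_0\in(0,1)$. Constants may depend on $\eta_0$ and the model, but not on $U$ or the configuration. Let $\phi\ge0$ be a radial mollifier supported in $B_1$. For kernels we write $\phi_r=r^{-n}\phi(\cdot/r)$. Put
$$r_k=2^k,\qquad p=1-\frac1{4n},\qquad f(s)=\min(s,s^p),$$
$$D=100n,\qquad U_k=\{x\in U:\operatorname{dist}(x,\partial U)>Dr_k\}.$$
The function $f$ is concave and subadditive. We write $\operatorname{avg}$ for mean values and $dO$ for Haar probability measure on $SO(n)$.

We use two known results on a ball.

* **Rigidity** [FJM]: $\min_{R\in SO(n)}\|\nabla u-R\|_2\le C\|\operatorname{dist}(\nabla u,SO(n))\|_2$.
* **Homotopy operator** [IL, §4]: there is a linear operator $\mathsf T$ on forms, bounded from $L^s$ to $W^{1,s}$ for $1<s<\infty$, such that $F=d\mathsf TF+\mathsf TdF$ and $|\mathsf TY(x)|\le C\int|Y(y)||x-y|^{1-n}dy$.

**Lemma 2.1.** *There are a smooth field $F$ on $U$, smooth symmetric fields $H,G$ on $\mathbb R^n$, and a set $K^*$ with the following properties on $U$.*

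(a) *$|F|\le C$, $|dF|\le C1_{K^*}$, and $w\ge c$ within distance $n$ of $K^*$. Circulations of $F$ around simple closed polygons avoiding $K^*$ lie in $\mathcal B$.*

(b) *$\operatorname{dist}^2(F(x),SO(n))+\int_{B(x,1/2)}|A-F(x)|^2\le Cw(x)$.*

(c) *For every $R\in SO(n)$,*
$$|\operatorname{sym}(R^TF)-I-H|+|G-\mathsf S_RH|\le C(|F-R|^2+w).$$

(d) *$\|H\|_{L^2(\mathbb R^n)}^2\le CE$ and $\|G\|_{L^2(\mathbb R^n)}^2\le(1+\eta_0)E$.*

*Proof.* Let $K'=K\cup\{x:\int_{B(x,1)}W(A)\ge1\}$ and $K^*=\{\operatorname{dist}(\cdot,K')\le1\}$. Put $A'=I$ on $K'$ and $A'=A$ elsewhere, and let $F=A'*\phi_{1/2}$.

A ball of radius $1/2$ lies either in $K'$ or in a unit ball centred outside $K'$. Hence $\int_{B(x,1/2)}|A'|^2\le C$, and $|F|+|\nabla F|\le C$. Off $K^*$, the field $F$ is closed and has the circulations of $A$. If $\operatorname{dist}(x,K^*)\le n$, then $B(x,C_0)$ contains a unit ball of energy at least $1$ or a ball of radius $\lambda$ inside $K$. This proves (a).

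Statement (b) holds for both $A$ and $A'$. It follows from rigidity if $x\notin K^*$, and from $w(x)\ge c$ otherwise.

For a matrix $X$ with nearest rotation $R(X)$ put
$$h(X)=\tfrac12(X^TX-I)1_{\{|X-R(X)|\le\delta\}},\qquad \tilde h(X)=\mathsf S_{R(X)}h(X).$$
For small $\delta=\delta(\eta_0)$, Taylor's formula gives $|\tilde h|^2\le(1+\eta_0)W$. The identity
$$\tfrac12(X^TX-I)=\operatorname{sym}(R^TX)-I+\tfrac12(X-R)^T(X-R)$$
and the Lipschitz continuity of $\mathsf S_R$ give
$$|\operatorname{sym}(R^TX)-I-h(X)|+|\tilde h(X)-\mathsf S_Rh(X)|\le C|X-R|^2 .$$
Restrict $h(A')$ and $\tilde h(A')$ to the unit neighbourhood of $U$, and convolve them with $\phi_{1/2}$ to define $H$ and $G$. Then (d) is immediate, and (c) follows from (b) for $A'$. ∎

Write $\mu=dF$, extended by zero outside $U$. Let $F_k,H_k,\mu_k$ be the convolutions with $\phi_{r_k}$. Choose measurably a rotation $R_k(x)$ nearest to $F_k(x)$. The linearization error is
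$$q_k(x)=\operatorname{avg}_{B(x,4nr_k)}\big(|F-R_k(x)|^2+w\big).$$

**Lemma 2.2.** *For $k\ge0$,*
$$\int_{U_{k-1}}q_k\le Cr_kE,\qquad r_k^{-2}\int_{U_{k-1}}f(r_kq_k)\le Cr_k^{p-1}E .$$

*Proof.* Let $\bar w$ be the mean of $w$ on $B(x,4nr_k)$. Dilate this ball to the unit ball without changing the values of $F$. Put $Y=\mathsf TdF=F-d\mathsf TF$, and fix $s$ with $1/p<s<n/(n-1)$.

The kernel bound gives $\|Y\|_s\le Cr_k\bar w$. Since $F$ is bounded, $\|Y\|_{s'}\le C_{s'}$ for every finite $s'$. Hölder's inequality gives $\|Y\|_2^2\le C(r_k\bar w)^{1/p}$.

Apply rigidity to $F-Y$. Replacing the resulting rotation $R$ by $R_k(x)$ costs only a constant factor, because $|R_k(x)-R|\le2|F_k(x)-R|$. Thus
$$q_k\le C\big(\bar w+\min\{1,(r_k\bar w)^{1/p}\}\big).$$
It follows that $q_k\le Cr_k\bar w$ and $f(r_kq_k)\le Cr_k^{1+p}\bar w$. Integrate in $x$. ∎

## 3. Summability over scales

For an oriented triangle or square $\Sigma$, let $b(\Sigma)=\int_{\partial\Sigma}F$. Let $\mathcal T$ be the finite set of oriented triangles with vertices in $\{0,1\}^n$. For $k\in\mathbb Z$ define
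$$s_k(x,O)=\sum_{T\in\mathcal T}|b(x+r_kOT)|^p,\qquad \mathbf M_k=r_k^{-2}\iint_{U_k}s_k\,dx\,dO .$$

An *edge* is a segment joining any two vertices of a unit lattice cube.

**Lemma 3.1.** *For $T\in\mathcal T$ and $\Lambda\in\mathbb N$ there is a set $\mathcal C\subset\{0,\dots,\Lambda-1\}^n$ of at most $C\Lambda$ points with the following property. If $a(y,y')=-a(y',y)\in\mathbb R^n$ is defined on the edges in $[0,\Lambda]^n$ and extended additively to paths, then*
$$|a(\partial(\Lambda T))|\le C\Lambda\sum_{z\in\mathcal C}\sum_{T'\in\mathcal T}|a(\partial(z+T'))|+C\Lambda\sum_{\rm edges}|a(y,y')\cdot(y'-y)| .$$

*Proof.* Let $e(z)$ be the sum of the terms $|a(\partial(z+T'))|$ and $|a(y,y')\cdot(y'-y)|$ belonging to the cube $z+[0,1]^n$.

If $e(0)=0$, then $a(y,y')=u(y')-u(y)$ on $\{0,1\}^n$, where $u(0)=0$ and $u(y)\cdot y'+u(y')\cdot y=0$. Taking $y'=e_i$ shows that $u$ is linear and skew. By finite dimensionality there are therefore, in general, skew matrices $X_z$ with
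$$|a(y,y')-X_z(y'-y)|\le Ce(z)$$
on each cube. A skew matrix is determined by its restriction to a hyperplane. Hence $|X_z-X_{z'}|\le C(e(z)+e(z'))$ for cubes sharing a facet.

The $3\Lambda$ edges of $\partial(\Lambda T)$ lie in a facet-connected family of at most $C\Lambda$ cubes, indexed by $\mathcal C$. Fix $z_0\in\mathcal C$. On each of these edges, $a$ differs from $X_{z_0}(y'-y)$ by at most $C\sum_{\mathcal C}e(z)$. Sum around the closed path. ∎

**Proposition 3.2.** *We have $\mathbf M_k\le Cr_k^{2p-2}E$ for $k\le0$, and $\sum_{k\ge0}\mathbf M_k\le CE$.*

*Proof.* For $k\le0$, Stokes' theorem and Lemma 2.1(a) give $s_k\le Cr_k^{2p}w$. This is the first claim. Subdividing triangles at their midpoints gives $\mathbf M_{k+1}\le C\mathbf M_k$.

Let $k\ge0$, and let $\Sigma$ be a triangle in $\mathcal T$ or a unit coordinate square. If $b(x+r_kO\Sigma)\notin\mathcal B$, the boundary meets $K^*$, so the integral of $w$ along it is at least $c$. Hence
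$$r_k^{-2}\big|\{x\in U_k:b(x+r_kO\Sigma)\notin\mathcal B\}\big|\le CE/r_k. \tag{3.1}$$

Let $\Lambda=2^m$ and $x\in U_{k+m}$. Apply Lemma 3.1 with $a(y,y')$ the integral of the 1-form $O^T(R^TF-I-H_k(x))$ along $x+r_kO[y,y']$. Lemma 2.1(c) gives
$$|b(x+r_{k+m}OT)|\le C\Lambda\sum_{z\in\mathcal C,\,T'}|b(x+r_kO(z+T'))|+C_\Lambda u_k+C_\Lambda v_k,$$
where, with $e$ running over the edges in $[0,\Lambda]^n$,
$$u_k=r_k\sum_e\big|\operatorname{avg}_{x+r_kOe}H-H_k(x)\big|,\qquad v_k=r_k\min_R\sum_e\operatorname{avg}_{x+r_kOe}(|F-R|^2+w).$$
Call the vector on the left $b$. If $0<|b|<\tau$, then $b\notin\mathcal B$. If $|b|\ge\tau$, one of the three terms on the right is at least $|b|/3\ge\tau/3$. Therefore
$$|b|^p\le C\Lambda^p\sum_{z\in\mathcal C}s_k(x+r_kOz,O)+C_\Lambda\big(u_k^2+f(v_k)+1_{b\notin\mathcal B}\big).$$
Integrating, and using $\#\mathcal C\le C\Lambda$ and (3.1), we obtain
$$\mathbf M_{k+m}\le C\Lambda^{p-1}\mathbf M_k+C_\Lambda r_k^{-2}\iint_{U_{k+m}}\big(u_k^2+f(v_k)\big)+C_\Lambda E/r_k. \tag{3.2}$$
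Fix $m\ge1$ so that $C\Lambda^{p-1}\le1/2$. It remains to sum the middle term over $k\ge0$.

Each difference in $u_k/r_k$ is obtained from $H$ by a Fourier multiplier $m_O(r_k\xi)$, where
$$m_O(\xi)=\int_0^1e^{i\xi\cdot O(y+s(y'-y))}ds-\hat\phi(\xi).$$
We have $|m_O(\xi)|\le C|\xi|$. Also $\int|m_O(\xi)|^2dO\le C/|\xi|$, because $\int_{S^{n-1}}\min(1,|\xi\cdot v|^{-2})\,dv\le C/|\xi|$. Plancherel's theorem gives
$$\sum_kr_k^{-2}\iint u_k^2\le C\|H\|_2^2\le CE .$$

The mean of $v_k$ over $B(x,r_k)$ is at most $Cr_{k+m}q_{k+m}(x)$. Jensen's inequality and Lemma 2.2 give $r_k^{-2}\iint_{U_{k+m}}f(v_k)\le Cr_k^{p-1}E$. Summing (3.2) proves the proposition. ∎

We now pass from circulations to averages of $\mu$. Let $\square=[0,1]^2\times\{0\}$ and $b_k(x,O)=b(x+r_kO\square)$. Apply Stokes' theorem to the strips swept out by the boundary of a translated square. For $j\le k$ this gives
$$|b_k(x+r_jOe_l,O)-b_k(x,O)|^p\le\sum_zs_j(x+r_jOz,O), \tag{3.3}$$
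where $z$ runs over a fixed list of at most $4\cdot2^{k-j}$ lattice points with $r_j|z|\le3r_k$.

Define the blow-up $\mu^{x,k}(y)=r_k^2\mu(x+r_ky)$. For a distribution $Z$ let
$$t(Z)=\sup\{|\langle Z,\zeta\rangle|:\zeta\in C_c^\infty(B_4),\ |\nabla\zeta|\le1\},\qquad t_k(x)=t(\mu^{x,k}).$$
Then $r_k^2|\mu_k|\le Ct_k(x)$ on $B(x,2r_k)$. For $x\in U_{k+1}$ put
$$\mathcal N_k(x,O)=\sum_{i\ge0}2^{3i/2}\operatorname{avg}_{B(x,Dr_k)}s_{k-i}(\cdot,O).$$

**Lemma 3.3.** *For every $O$ we have $t_k(x)^p\le C\mathcal N_k(x,O)$. For fixed $O$ and $i\ge0$, any family of functions $y\mapsto b_{k-i}(x+r_ky,O)$ with $\mathcal N_k(x,O)$ bounded is precompact in $L^1(B_1)$.*

*Proof.* Use coordinates in which $x=0$, $r_k=1$ and $O=I$, and write $\mathcal N=\mathcal N_k(x,O)$. Let $c_i$ be the function in the statement and $v_i=|c_i|^{p-1}c_i$. Then $\|v_i\|_{L^1(B_D)}\le C2^{-3i/2}\mathcal N$, and
$$\|v_i(\cdot+2^{-j}e_l)-v_i\|_{L^1(B_{D/2})}\le C2^{-i}2^{-j/2}\mathcal N\qquad(j\ge0).$$
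For $j\ge i$ this follows from (3.3), since $c\mapsto|c|^{p-1}c$ is $p$-Hölder. For $j<i$ it follows from the $L^1$ bound. Binary expansion gives
$$\|v_i(\cdot+h)-v_i\|_{L^1(B_9)}\le C2^{-i}|h|^{1/2}\mathcal N\qquad(|h|\le1).$$
We use the identity
$$v*\phi_r-v*\phi_s=\phi_r*(v-v*\phi_s)-\phi_s*(v-v*\phi_r). \tag{3.4}$$
Since $n(1-p)=1/4$, Young's inequality yields
$$\|v_i*\phi_{2^{-j}}-v_i*\phi_{2^{-j-1}}\|_{L^{1/p}(B_7)}\le C2^{-i}2^{-j/4}\mathcal N .$$
Thus $v_i$ is precompact in $L^{1/p}(B_7)$, $c_i$ is precompact in $L^1(B_7)$, and $\|c_i\|_{L^1(B_7)}\le C(2^{-i}\mathcal N)^{1/p}$.

The function $c_i$ is a sum of four translates of $c_{i+1}$. For $\zeta$ as in the definition of $t$, it follows that
$$\Big|\int\zeta\,(4^ic_i-4^{i+1}c_{i+1})\Big|\le C2^{i(1-1/p)}\mathcal N^{1/p}.$$
This is summable, and $4^ic_i\to\mu^{x,k}(e_1,e_2)$. The other coordinate planes are treated identically. ∎

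Since $2-2p<1/2$, Proposition 3.2 and Lemma 3.3 give our basic estimate:
$$\sum_{k\ge0}r_k^{-2}\iint_{U_{k+1}}(t_k^p+\mathcal N_k)\,dx\,dO\le C\sum_{k,i\ge0}2^{-i/2}\mathbf M_{k-i}\le CE. \tag{3.5}$$

## 4. Most blow-ups are straight dislocations

A *flat dislocation* is a measure $b\otimes\omega\,\mathcal H^{n-2}\llcorner\Pi$, where $b\in\mathcal B$ (possibly zero) and $\Pi$ is an affine $(n-2)$-plane with unit normal 2-covector $\omega$.

The square $x+r_{k+m}O\square$ consists of $4^m$ squares of side $r_k$. If their circulations are $c_i$, put
$$d_{k,m}(x,O)=\sum_i|c_i|^p-\Big|\sum_ic_i\Big|^p .$$
If $|c_{i_0}|$ is maximal, concavity gives
$$d_{k,m}\ge(1-p)\sum_{i\ne i_0}|c_i|^p. \tag{4.1}$$
For $z\in\mathbb Z^n$, write $b=b_k(x,O)$ and $b'=b_k(x+r_kOz,O)$, and put
$$e_{k,z}=\min(|b|,|b'|,|b-b'|)^p,\qquad \mathrm{Def}_{k,z}=d_{k,1}+e_{k,z}+1_{b\notin\mathcal B}.$$

**Lemma 4.1.** *For each $z$ and all $\ell\ge\ell_0(z)$,*
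$$\sum_{k\ge\ell}r_k^{-2}\iint_{U_{k+\ell}}\mathrm{Def}_{k,z}\le C\ell^{-1/2}E .$$

*Proof.* Let $\mathbf P_k=r_k^{-2}\iint_{U_k}|b_k|^p\le\mathbf M_k$. Then
$$0\le r_{k+m}^{-2}\iint_{U_{k+m}}d_{k,m}\le\mathbf P_k-\mathbf P_{k+m}.$$
So $\mathbf P_k$ is nonincreasing, and Proposition 3.2 gives $\mathbf P_\ell\le CE/\ell$. This bounds the contribution of $d_{k,1}$. The indicator is handled by (3.1).

Let $c_i$ be as above, and let $c_i'$ be the circulations after translation by $r_kOz$. Denote the corresponding values of $d_{k,m}$ by $d,d'$. Then
$$\sum_i\min(|c_i|,|c_i'|,|c_i-c_i'|)^p\le C(d+d')+\Big|\sum_ic_i-\sum_ic_i'\Big|^p .$$
Indeed, (4.1) controls every index which is not the chosen maximal index of both lists. For a common maximal index, express $c_i-c_i'$ through the two sums and the remaining terms.

Integrate, and apply (3.3) to the last term. If $2^m\ge|z|$, we obtain
$$r_k^{-2}\iint_{U_{k+m+2}}e_{k,z}\le C(\mathbf P_k-\mathbf P_{k+m})+C|z|2^{-m}\mathbf M_k .$$
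The sum over $k\ge\ell$ is at most $C(m/\ell+|z|2^{-m})E$. Take $m=\lfloor\sqrt\ell\rfloor$. ∎

Let $\mathfrak m$ be the measure $\sum_kr_k^{-2}dx$ on pairs $(x,k)$.

**Proposition 4.2.** *Let $\mathcal G$ be a sequentially open set of distributions containing all flat dislocations, and let $\eta>0$. There is $k_0$, independent of $U$ and the configuration, such that*
$$\mathfrak m\{(x,k):k\ge k_0,\ x\in U_{k+k_0},\ \mu^{x,k}\notin\mathcal G\}\le\eta E .$$

*Proof.* Suppose that for each $k_0=j$ there is a configuration whose exceptional set $X_j$ satisfies $\mathfrak m(X_j)>\eta E_j$.

**Step 1: selecting a limit.** Normalize $\mathfrak m\otimes dO$ to a probability measure on $X_j\times SO(n)$. Consider the random variables
$$\mathcal N_{k+i}(x,O)\quad(i\ge0),\qquad \operatorname{avg}_{B(x,\ell r_k)}\mathrm{Def}_{k+i,z}(\cdot,O)\quad(i\in\mathbb Z,\ \ell\in\mathbb N,\ z\in\mathbb Z^n).$$
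Each is defined for large $j$; set it to zero before that. By (3.5), each variable of the first kind has bounded expectation as $j\to\infty$. By Lemma 4.1, each of the second kind has expectation tending to zero.

Enumerate these variables as $Y^j_l$, $l\ge1$, and put
$$Y^j=\sum_l2^{-l}\frac{Y_l^j}{\mathbb EY_l^j+1/j}.$$
Choose $(x_j,k_j)\in X_j$ with $\int Y^j(x_j,k_j,O)\,dO\le1$. By Lemma 3.3, $t_{k_j+i}(x_j)$ is bounded for each $i\ge0$. So a subsequence of $\mu^{x_j,k_j}$ converges to a closed distributional 2-form $Z$ on $\mathbb R^n$. We show that $Z$ is flat, which contradicts $\mu^{x_j,k_j}\notin\mathcal G$.

By Fatou's lemma, for almost every $O$ there is a further subsequence along which $Y^j(x_j,k_j,O)$ is bounded. Call such $O$ *good*. For good $O$ and every $i\in\mathbb Z$, Lemma 3.3 shows that $b_{k_j+i}(x_j+r_{k_j}y,O)$ converges in $L^1_{\rm loc}$ along that subsequence. Its limit is $c_i(y)=\int_{y+2^iO\square}Z$, understood as a convolution of distributions. Since the defects tend to zero, the following hold almost everywhere.

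* (i) $c_i(y)\in\mathcal B$.
* (ii) At most one of the four subsquares of $y+2^iO\square$ has nonzero circulation.
* (iii) If $z\in\mathbb Z^n$ and $c_i(y)$, $c_i(y+2^iOz)$ are both nonzero, then they are equal.

**Step 2: each component of $Z$ has a sign.** Fix a good $O$. For almost every $y$, all nonzero values $c_i(y+Oz)$, with $i\in\mathbb Z$ and $z$ dyadic rational, coincide. To see this, use (ii) to pass to subsquares on a common fine grid, and then use (iii).

The common value, taken to be zero if there is none, is a measurable function of $y$. It is invariant under a dense group of translations, so it equals a constant $b_O$ almost everywhere. Thus $c_i\in\{0,b_O\}$. Since $4^{-i}c_i\to Z(Oe_1,Oe_2)$ as $i\to-\infty$, this component is $b_O$ times a nonnegative measure.

**Step 3: $Z$ has constant direction.** For nonnegative test functions $\zeta,\zeta'$, consider the trilinear forms
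$$P(a,u,v)=a\cdot\langle Z,\zeta\rangle(u,v),\qquad P'(a,u,v)=a\cdot\langle Z,\zeta'\rangle(u,v).$$
By Step 2 and continuity, $PP'\ge0$ everywhere. Two linear functionals with nonnegative product are proportional. So, where $P\ne0$, the ratio $P'/P$ is independent of each of $a,u,v$ separately, and is locally constant. If $P\not\equiv0$, it follows that $P'=cP$ as polynomials, with $c\ge0$.

Hence either $Z=0$, which is flat, or $Z=Z_0\sigma$ with a constant $Z_0\ne0$ and a nonzero measure $\sigma\ge0$.

**Step 4: $Z$ is flat.** Let $V=\{\xi:\xi\wedge Z_0=0\}$. A nonzero 2-covector has at most two independent linear factors, so $\dim V\le2$. If $\dim V=2$, then $Z_0$ is a vector times the area form of $V$. The equation $dZ=0$ says that $\sigma$ is invariant under translations in $V^\perp$.

Choose a good $O$ such that $Z_0(Oe_1,Oe_2)\ne0$ and the plane $\pi=\operatorname{span}(Oe_1,Oe_2)$ satisfies $\pi+V^\perp=\mathbb R^n$. Choose a complement $Y\subset V^\perp$ of $\pi$. Then $\sigma$ is the product of a measure $\sigma'$ on $\pi$ with Lebesgue measure on $Y$. The circulation of a square parallel to $\pi$ is a fixed nonzero vector times the $\sigma'$-measure of its projection along $Y$.

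If $\sigma'$ had two points in its support, generic large squares would contain two distinct dyadic subsquares of equal size with nonzero circulation. This contradicts (ii). So $\sigma'$ is a point mass. It follows that $V^\perp=Y$ and that $Z=b\otimes\omega\,\mathcal H^{n-2}\llcorner\Pi$ for a translate $\Pi$ of $Y$. By (i), $b\in\mathcal B$. ∎

## 5. The sharp energy per scale

Fix a radial $\rho\in C_c^\infty(B_1)$ with $\int_0^\infty|\hat\rho(se_1)|^2ds/s=1$, for example a multiple of $\Delta\phi$. Then
$$\int_0^\infty\|\rho_s*G\|_2^2\,\frac{ds}s=\|G\|_2^2. \tag{5.1}$$

**Lemma 5.1.** *Given $\eta>0$, there are a radius $\ell$ and tensor-valued kernels $P^R,\Gamma^R\in C_c^\infty(B_\ell)$, continuous in $R\in SO(n)$, with these properties.*

(a) *Convolution with $P^R$ has norm at most $1$ on $L^2$.*

(b) *For every matrix field $\beta$, $\ P^R_s*\rho_s*\mathsf S_R\operatorname{sym}(R^T\beta)=s\Gamma^R_s*d\beta$.*

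(c) *If $Z=b\otimes\omega\,\mathcal H^{n-2}\llcorner\Pi$, the integral of $|s\Gamma_s^R*Z|^2$ over a 2-plane normal to $\Pi$ lies between $(1-\eta)\psi_R(b,\omega)$ and $\psi_R(b,\omega)$.*

*Proof.* The Saint-Venant operator on symmetric fields is
$$(\mathcal Rh)_{ijkl}=\partial_i\partial_kh_{jl}-\partial_j\partial_kh_{il}-\partial_i\partial_lh_{jk}+\partial_j\partial_lh_{ik}.$$
For $\xi\ne0$, its symbol $\mathcal R(\xi)$ has kernel $N_\xi=\{\operatorname{sym}(a\otimes\xi):a\in\mathbb R^n\}$. If $Z=d\beta$, then
$$2(\mathcal R\operatorname{sym}\beta)_{ijkl}=\partial_iZ^j_{kl}-\partial_jZ^i_{kl}+\partial_kZ^l_{ij}-\partial_lZ^k_{ij}. \tag{5.2}$$

Let $\pi_R(\xi)$ be the orthogonal projection onto $(\mathsf S_RN_\xi)^\perp$. Then
$$|\pi_R(\xi)\mathsf S_R\operatorname{sym}(R^TX)|^2=\min_aQ_R(X+a\otimes\xi).$$
Also $\pi_R(\xi)=\mathsf K_R(\xi)\mathcal R(\xi)\mathsf S_R^{-1}$, where the pseudoinverse $\mathsf K_R(\xi)$ is smooth for $\xi\neq0$ because the rank is constant.

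Take a smooth $\chi$, compactly supported in $(0,\infty)$, with $0\le\chi\le1-\eta/4$ and with $\chi=1-\eta/4$ on a large interval $[1/M,M]$. The inverse Fourier transform of $\chi(|\xi|)\mathsf K_R(\xi)$ is a Schwartz function. Cut it off outside a large ball to obtain $\Xi^R$.

Let $P^R$ be the kernel of $u\mapsto\Xi^R*\mathcal R(\mathsf S_R^{-1}u)$. Its symbol is $(\chi(|\xi|)+\text{error})\,\pi_R(\xi)$, with an error as uniformly small as we wish. This gives (a). Identity (5.2), applied to $R^T\beta$, defines $\Gamma^R$ and gives (b).

For (c), scale to $s=1$ and assume $0\in\Pi$. The planar Fourier transform of $\Gamma^R*Z$ is $\hat\Gamma^R(\xi)(b\otimes\omega)$ for $\xi\perp\Pi$. At $\xi=r\xi(\varphi)$ we have $b\otimes\omega=i\xi\wedge X$ with $X=-ir^{-1}b\otimes\xi'(\varphi)$. By (b) and Plancherel's theorem, the integral in (c) equals
$$\frac1{4\pi^2}\int_0^{2\pi}\!\!\int_0^\infty\big|\hat\rho(\xi)\hat P^R(\xi)\mathsf S_R\operatorname{sym}(R^Tb\otimes\xi'(\varphi))\big|^2\frac{dr}r\,d\varphi .$$
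For large $M$ and small error this has the stated bounds. ∎

**Proposition 5.2.** *For every $N\ge1$ and all sufficiently large $k_0$, independently of $U$ and the configuration,*
$$\log2\sum_{k\ge k_0}\int_{U_{k+k_0}\cap\{r_k^2|\mu_k|\le N\}}g_{R_k}(\mu_k)\,dx\le(1+2\eta_0)E .$$

*Proof.* Let $\eta>0$ be small. With respect to $\mathfrak m$, the integrand is $g_{R_k}(\langle\mu^{x,k},\phi\rangle)\le C\min(t_k,N)$. By (3.5), the regions $t_k\le\delta$ and $t_k\ge1/\delta$ contribute at most $C(\delta^{1-p}+N\delta^p)E$. Fix $\delta$ so that this is at most $\eta E$. The remaining region $X$ satisfies $\mathfrak m(X)\le C\delta^{-p}E$. Put $\delta'=\eta\delta^p$.

With the kernels of Lemma 5.1 and a large integer $m$, define
$$\mathcal E(Z,R)=\int_{2^{-m-1}}^{2^{-m}}\int\phi\,|s\Gamma_s^R*Z|^2\,dy\,\frac{ds}s .$$
For flat $Z$, the function $s\Gamma_s^R*Z$ is invariant along $\Pi$ and supported within distance $\ell s$ of $\Pi$. Hence
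$$\mathcal E(Z,R)\ge(1-\eta)\log2\ \psi_R(b,\omega)\int_\Pi\phi-C\ell2^{-m}|b|^2 .$$
On the other hand, $g_R(\langle Z,\phi\rangle)\le\psi_R(b,\omega)\int_\Pi\phi$. If $\Pi$ misses $B_1$, this is zero. If $\Pi$ meets $B_1$, then $|b|\le Ct(Z)$. So for large $m$, every flat dislocation belongs to
$$\mathcal G=\{t(Z)>1/\delta\}\cup\big\{\mathcal E(Z,R)>(1-\eta)\log2\ g_R(\langle Z,\phi\rangle)-\delta'\ \text{ for all }R\big\}.$$
This set is sequentially open, because $t$ is lower semicontinuous and $SO(n)$ is compact. We also take $m$ so large that $2^{-m}(\ell+1)<1$, and that $\phi^+(y)=\sup_{B(y,2^{-m}\ell)}\phi$ has integral at most $1+\eta$.

Remove from $X$ the points where $\mu^{x,k}\notin\mathcal G$ or $r_kq_k>\delta''$, with $\delta''$ chosen below. By Proposition 4.2 and Lemma 2.2, they contribute at most $\eta E$ once $k_0$ is large.

At a remaining point, put $R=R_k(x)$, $\beta=r_k(F(x+r_k\cdot)-R)$ and $u=r_kG(x+r_k\cdot)$. Then $d\beta=\mu^{x,k}$, and Lemma 2.1(c) gives
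$$\|\mathsf S_R\operatorname{sym}(R^T\beta)-u\|_{L^1(B_2)}\le C\delta''.$$
For $s\le2^{-m}$ and any $v$, we have $\int\phi|P_s^R*v|^2\le\int\phi^+|v|^2$. This follows by applying Lemma 5.1(a) to $v$ restricted to the $\ell s$-neighbourhood of each superlevel set of $\phi$.

Thus, if $\delta''$ is small in terms of $m,\eta,\delta'$, Lemma 5.1(b) gives
$$(1-\eta)\log2\ g_{R_k}(r_k^2\mu_k(x))\le(1+\eta)\int_{2^{-m-1}}^{2^{-m}}\int\phi^+|\rho_s*u|^2dy\,\frac{ds}s+2\delta'.$$
Integrate against $\mathfrak m$. By (5.1), the right side contributes at most $(1+\eta)^2\|G\|_2^2+C\eta E$. Now use Lemma 2.1(d) and take $\eta$ small. ∎

## 6. Proof of Theorem A

### Compactness

Take a ball $B\Subset\Omega$ and apply Sections 2–5 to $A_\varepsilon(\varepsilon\,\cdot)$ on $U=B/\varepsilon$. After extracting the limit $\mathfrak e$, we have
$$\limsup\varepsilon^{n-1}E\le\mathfrak e(\overline B).$$
Let $F^\varepsilon=F(\cdot/\varepsilon)$. On compact subsets of $B$ and for small $h$, the first estimate of Lemma 2.2 gives
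$$\int|F^\varepsilon(x+h)-F^\varepsilon(x)|^2dx\le C(\varepsilon+|h|).$$
By the Kolmogorov–Riesz theorem and Lemma 2.1(b), subsequences of $F^\varepsilon$ and $A_\varepsilon$ converge in $L^2_{\rm loc}(B)$ to the same $SO(n)$-valued field $A$. So does $F_k(\cdot/\varepsilon)$ for each fixed $k$. A diagonal argument, together with $\int_\Omega W(A_\varepsilon)\to0$, gives convergence in $L^2(\Omega)$.

### From length scales to angles

For an invertible matrix $X$, consider the map on $n$-tuples of matrices
$$(Y_l)_l\longmapsto\Big(\sum_ldx_l\wedge Y_l,\ \big(\operatorname{sym}(X^TY_l)\big)_l\Big).$$
It is injective, because a 3-tensor which is symmetric in one pair of indices and skew in another vanishes. By counting dimensions it is bijective. Write its inverse as $(Z,h)\mapsto\mathcal L(X)Z+\mathcal M(X)h$ near $SO(n)$. Extend $\mathcal L,\mathcal M$ to smooth functions with compact support.

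Let $k\ge0$ and $x\in U_{k+1}$. On $B(x,2r_k)$ we have $|F_k-R_k(x)|+r_k|\nabla F_k|\le Cq_k(x)^{1/2}$. Together with Lemma 2.1(c), this gives
$$\operatorname{sym}(X^T\partial_lF_k)=\partial_lH_k+O(q_k(x)/r_k) \tag{6.1}$$
on that ball, both for $X=R_k(x)$ and for $X=F_k$. The first choice shows that
$$o_k(x):=\sup_{B(x,2r_k)}|F_k-F_k(x)|\le C\big(t_k/r_k+h_k+q_k\big)(x),\qquad h_k(x):=r_k\sup_{B(x,2r_k)}|\nabla H_k| .$$
The Sobolev inequality and Plancherel's theorem give
$$\sum_k\|h_k\|_2^2\le C\sum_k\sum_{i=1}^{n+1}r_k^{2i}\|\nabla^iH_k\|_2^2\le CE .$$
Put
$$a_k=\|h_k\|_2^2+r_k^{-2}\int_{U_{k+1}}\big(t_k^p+f(r_kq_k)\big).$$
Then $\sum_{k\ge0}a_k\le CE$, by (3.5) and Lemma 2.2. Whenever $r_k\vartheta\ge1$, the bound on $o_k$ gives
$$\int_{U_{k+1}}\min(1,o_k/\vartheta)^2\le C(r_k\vartheta)^{-p}r_k^2a_k. \tag{6.2}$$

For a map $\Theta:\mathbb R^{n\times n}\to\mathbb R^n$, write $D\Theta(X)[Y]=\sum_lD\Theta^l(X)Y_l$. Thus $\operatorname{div}\Theta(F)=D\Theta(F)[\nabla F]$.

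**Lemma 6.1.** *Let $L,\Lambda,N\ge1$, $0\le k_0\le k_1$ and $\vartheta_k=\Lambda2^{-k}$, with $\vartheta_{k_0}\le2$. For $k_0\le k\le k_1$, let $\zeta_k\in C_c^1(B)$ satisfy $|\zeta_k|\le1$, and let $\Theta_k$ satisfy $|D^i\Theta_k|\le L\vartheta_k^{1-i}$ for $i=0,1,2$. Put*
$$\delta=N^{-p}+2^{-(1-p)k_0},\qquad V_k=\{x\in\varepsilon^{-1}\operatorname{spt}\zeta_k:\ r_k^2|\mu_k(x)|\le N\}.$$
*Then*
$$\sum_k\Big|\int\Theta_k(A)\cdot\nabla\zeta_k\Big|\le\limsup_{\varepsilon\to0}\varepsilon^{n-1}\sum_k\int_{V_k}\big|D\Theta_k(F_k)[\mathcal L(F_k)\mu_k]\big|+CL\big(\Lambda\sqrt\delta+\Lambda^{-p/2}\big)\mathfrak e(\overline B).$$

*Proof.* For a small constant $c$ let
$$Y_k=\{x\in U_{k+1}:t_k>cN\text{ or }r_kq_k>c\},\qquad y_k=r_k^{-2}|Y_k| .$$
By (3.5) and Lemma 2.2, $\sum_{k\ge k_0}y_k\le C\delta E$.

Fix $k$, and put $\zeta=\zeta_k(\varepsilon\,\cdot)$ and $\chi=1-1_{Y_k}*\phi_{r_k}$. Then $\int(1-\chi)=|Y_k|$ and $\int|\nabla\chi|\le C|Y_k|/r_k$. For small $\varepsilon$, integration by parts gives
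$$\Big|\int\Theta_k(F_k)\cdot\nabla\zeta+\int\zeta\chi\,D\Theta_k(F_k)[\nabla F_k]\Big|\le CL\vartheta_k|Y_k|/r_k=CL\Lambda y_k .$$
Every point where $\zeta\chi\ne0$ is within distance $r_k$ of $U_{k+1}\setminus Y_k$. Such a point lies in $V_k$, and $F_k$ is close to $SO(n)$ there. By (6.1),
$$\nabla F_k=\mathcal L(F_k)\mu_k+\mathcal M(F_k)\nabla H_k+\text{error}.$$
The first term gives the main term of the lemma. The error contributes at most
$$CL\int_{U_{k+1}\setminus Y_k}q_k/r_k\le CLr_k^{p-1}E .$$
It remains to bound $I_k=\int u\cdot\nabla H_k$. Here $u=\zeta\chi\Psi(F_k)$, where $\Psi=D\Theta_k\,\mathcal M$ satisfies $|\Psi|\le CL$ and $\operatorname{Lip}\Psi\le CL/\vartheta_k$.

Let $\omega_j=\sup_{|h|\le r_j}\|u(\cdot+h)-u\|_2$. By (3.4), in the form
$$F_i-F_{i+1}=(F_i-F_i*\phi_{r_{i+1}})-(F_{i+1}-F_{i+1}*\phi_{r_i}),$$
we have $|F_i-F_{i+1}|\le o_i+o_{i+1}$. So if $j\ge k$, $|h|\le r_j$ and $x,x+h\in U_{j+1}$, then
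$$|F_k(x+h)-F_k(x)|\le2\sum_{i=k}^j\big(o_i(x)+o_i(x+h)\big).$$
With (6.2), this gives
$$\omega_j\le CL\Big(C_\zeta\varepsilon^{-n/2}\min(1,\varepsilon r_j)+r_k\sqrt{y_k}+\sum_{i=k}^j(\Lambda2^{i-k})^{-p/2}r_i\sqrt{a_i}\Big). \tag{6.3}$$
This derivation applies while the $r_j$-neighbourhood of $\operatorname{spt}\zeta$ lies in $U_{j+1}$. For larger $j$ we have $\varepsilon r_j\ge c_\zeta$, and (6.3) follows from $\omega_j\le2\|u\|_2$.

Let $\pi_j$ be the $L^2$ norm of $\hat H$ on the annulus $\{1/2<r_j|\xi|\le1\}$, so that $\sum_j\pi_j^2\le CE$. On that annulus, $\hat u$ has $L^2$ norm at most $C\omega_j$, and $|\xi||\hat\phi(r_k\xi)|\le C2^{-|j-k|}/r_k$. Therefore
$$|I_k|\le C\sum_{j\in\mathbb Z}2^{-|j-k|}r_k^{-1}\omega_{\max(j,k)}\pi_j .$$
Insert (6.3). Its first term contributes $O(\varepsilon^{1-n/2}|\log\varepsilon|\sqrt E)=o(\varepsilon^{1-n})$.

For the other two terms, sum over $k$ by Cauchy–Schwarz, keeping $j-k$ and $i-k$ fixed. Since $\sum_{l\ge0}2^{-l}\sum_{l'=0}^l2^{l'(1-p/2)}<\infty$, we obtain
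$$\sum_k|I_k|\le CL(\sqrt\delta+\Lambda^{-p/2})E+o(\varepsilon^{1-n}).$$
Collect the estimates, multiply by $\varepsilon^{n-1}$, and let $\varepsilon\to0$. ∎

### Parts 1 and 2

Take $\Lambda=2$, $N=1$ and $k_0=0$. Let $\Theta_k(X)=\vartheta_k\sin(X_{ab}/\vartheta_k)e_l$, or the same with cosine. On $V_k$, the integrand in Lemma 6.1 is at most $C|\mu_k|\le Cr_k^{-2}t_k^p$. Use (3.5), take the supremum over the $\zeta_k$, and let $k_1\to\infty$. This gives
$$\sum_{k\ge0}\big|D\big(\vartheta_ke^{iA_{ab}/\vartheta_k}\big)\big|(B)\le C\mathfrak e(\overline B).$$
By the Vitali–Besicovitch covering theorem, the corresponding inequality holds between measures on $\Omega$.

The term $k=0$ shows that $A\in BV(\Omega)$, since $|A_{ab}|\le1$. By the $BV$ chain rule, every term dominates the diffuse part of $|DA_{ab}|$. That part must therefore vanish.

A jump of $A_{ab}$ of size $s\le2$ contributes at least $cs$ to each term with $\vartheta_k\ge s$. There are at least $c(1+|\log s|)$ such terms. Summing over $a,b$ proves part 2.

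### Part 3

Let $x_0\in J$ have traces $R^\pm$ and normal $\nu$. By the Hahn–Banach theorem, there is a linear functional $\mathsf l$ with $|\mathsf l|\le g_{R^-}$ and $\mathsf l(\nu\wedge(R^+-R^-))=\gamma$. Define a linear map $\Theta$ by
$$\Theta(X)\cdot v=\mathsf l(v\wedge X).$$
Then $\operatorname{div}\Theta(F)=\mathsf l(dF)$ for every smooth field $F$.

For small $\eta>0$, choose a smooth compactly supported $\chi:[0,\infty)\to[0,1]$ with $\chi=1$ on $[0,1]$ and $|s\chi'(s)|\le\eta$. Put
$$\Theta_k(X)=\chi\big(|X-R^-|/\vartheta_k\big)\,\Theta(X-R^-).$$
These maps satisfy the hypotheses of Lemma 6.1 with some $L=L(\eta)$, and they vanish for $|X-R^-|\ge L\vartheta_k$.

Choose $\Lambda$ large, then $N$, then $k_0$, all independently of $x_0$. We can arrange that the error in Lemma 6.1 is at most $\eta\,\mathfrak e(\overline B)$, that $L\vartheta_{k_0}\le\eta$, and that Proposition 5.2 applies. Where $D\Theta_k(F_k)\ne0$ we then have $|R_k-R^-|\le2\eta$, so
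$$\big|D\Theta_k(F_k)[\mathcal L(F_k)\mu_k]\big|\le|\mathsf l(\mu_k)|+C\eta|\mu_k|\le(1+C\eta)g_{R_k}(\mu_k).$$
If $\eta$ is small in terms of $\eta_0$, Lemma 6.1 and Proposition 5.2 yield
$$\log2\sum_{k=k_0}^{k_1}\Big|\int\Theta_k(A)\cdot\nabla\zeta\Big|\le(1+3\eta_0)\,\mathfrak e(\overline B)\qquad(\zeta\in C_c^1(B),\ |\zeta|\le1).$$

Sum only over those $k\ge k_0$ with $\vartheta_k\ge\theta$. There are at least $\log_2(1/\theta)-k_0$ of them, and each satisfies $(\Theta_k(R^+)-\Theta_k(R^-))\cdot\nu=\gamma$. Take $B=B(x_0,r)$ and $\zeta=\zeta_0((\cdot-x_0)/r)$. Let $r\to0$, and then let $\zeta_0\uparrow1_{B_1}$. If $v_{n-1}$ is the volume of the unit $(n-1)$-ball, we obtain
$$\liminf_{r\to0}\frac{\mathfrak e(\overline B(x_0,r))}{v_{n-1}r^{n-1}}\ge\frac{\gamma\,(\log(1/\theta)-k_0\log2)}{1+3\eta_0}.$$
A Radon measure whose upper $(n-1)$-density is at least $t$ on a Borel set dominates $t\mathcal H^{n-1}$ on that set [AFP, Theorem 2.56]. Since $\eta_0$ is arbitrary, part 3 follows. ∎

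## 7. Proof of Theorem B

First fix $R=R^-$ and $\nu$, and choose spatial coordinates with $\nu=e_n$. Let $\mathcal V=\{\nu\wedge M:M\nu=0\}$ and $\mathbb T=\mathbb R/\mathbb Z$.

A *network* is a compact polyhedral $(n-2)$-cycle on $\mathbb T^{n-1}\times\mathbb R$ with coefficients in $\mathcal B$. We write it as a closed 2-form
$$Z=\sum_jb_j\otimes\omega_j\,\mathcal H^{n-2}\llcorner\sigma_j,$$
where the faces $\sigma_j$ meet only in the $(n-3)$-skeleton. Its *flux* is $\int Z\in\mathcal V$. Its *cost* is
$$\Psi(Z)=\sum_j\psi_R(b_j,\omega_j)\mathcal H^{n-2}(\sigma_j).$$

**Step 1: almost optimal networks.** We claim that there are finitely many nonzero networks $Z^i$, with fluxes $\nu\wedge M_i$ and $M_i\nu=0$, such that every $M$ with $M\nu=0$ can be written as
$$M=\sum_is_iM_i,\qquad s_i\ge0,\qquad\sum_is_i\Psi(Z^i)\le(1+\eta)g_R(\nu\wedge M). \tag{7.1}$$

Let $Z_0\in\mathcal V$ satisfy $g_R(Z_0)=1$, and let $\delta>0$. Write $Z_0=\sum_jb_j\otimes(\xi_j\wedge\xi_j')$, with cost less than $1+\delta$ in the definition of $g_R$. Approximate the $\xi_j,\xi_j'$ by rational vectors, and approximate $Z_0$ by $Z_0'\in\mathcal V\cap(\mathcal B\otimes\Lambda^2\mathbb Q^n)$. Expand the small rational remainder using a basis of $\mathcal B$ and the coordinate 2-covectors.

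This gives a decomposition of $Z_0'$ with rational covectors and cost less than $1+2\delta$. For some positive integer $q$, it gives a decomposition of $qZ_0'$ with $\xi_j,\xi_j'\in\mathbb Z^n$ and cost less than $q(1+2\delta)$. Discard zero terms.

Each fibre of the map $x\mapsto(\xi_j\cdot x,\xi_j'\cdot x)$ from $\mathbb T^n$ to $\mathbb T^2$ is a union of flat subtori. By the coarea formula it has measure $|\xi_j\wedge\xi_j'|$. Take generic fibres with multiplicities $b_j$. They overlap only in null sets, and form a cycle on $\mathbb T^n$ with flux $qZ_0'$ and cost less than $q(1+2\delta)$.

If $n\ge3$, slice this cycle by a generic hypertorus $\{x_n=s\}$. The slice is Poincaré dual to the restriction of $qZ_0'$ to $\nu^\perp$, which is zero. The homology of a torus has no torsion, so the slice bounds a polyhedral chain in the hypertorus with coefficients in $\mathcal B$.

Lift $m$ consecutive periods to the cylinder. Close the two ends with copies of this chain of opposite sign; no caps are needed when $n=2$. The fluxes of the caps cancel. The resulting network has flux $mqZ_0'$, and for large $m$ its cost is at most $mq(1+3\delta)$.

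Apply this construction to a sufficiently fine finite net of the unit sphere of $(\mathcal V,g_R)$. The convex hull of the resulting $Z_0'$ contains the ball of radius $1-\delta$. For small $\delta$ this proves (7.1).

**Step 2: the strain of a network.** Let $Z$ have flux $\nu\wedge M$, with $M\nu=0$, and put $d(x)=\operatorname{dist}(x,\operatorname{spt}Z)$. We construct $\beta\in L^1_{\rm loc}$ with $d\beta=Z$, equal to $0$ below a slab and to $M$ above it, such that
$$|\beta|\le C(1+1/d),\qquad\int_{\text{slab}\cap\{d>s\}}Q_R(\beta)=(\Psi(Z)+o(1))\log\frac1s\quad(s\to0). \tag{7.2}$$
From now on, constants may depend on the networks.

For $\xi\ne0$ and $\xi\wedge Y=0$, let $\mathsf N(\xi)Y$ be the unique minimizer of $Q_R(X)$ subject to $\xi\wedge X=Y$. Extend $\mathsf N(\xi)$ by zero on the orthogonal complement. It is smooth, odd and homogeneous of degree $-1$. The inverse Fourier transform $\mathsf k$ of $-i\mathsf N$ is therefore real, smooth away from $0$, and homogeneous of degree $1-n$.

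Let $\beta^0=(\chi\mathsf k)*Z$, where $\chi$ is a cutoff equal to $1$ near $0$. The Fourier transform of $(1-\chi)\mathsf k$ decays rapidly at infinity. Hence $Y=Z-d\beta^0$ is smooth. It is also closed and compactly supported, with integral $\nu\wedge M$.

The form $\int_{-\infty}^{x_n}Y(x',t)(\nu,\cdot)\,dt$ is a primitive of $Y$. For large $x_n$ it is a closed form on $\mathbb T^{n-1}$ with mean $M$, so it equals $M+du$. Subtract the differential of $u$ times a cutoff in $x_n$, and add $\beta^0$. This defines $\beta$.

The pointwise bound in (7.2) follows from $|Z|(B(x,r))\le Cr^{n-2}$ for $r\le1$. Near a face $\sigma_j$, and at distance at least $\delta$ from the skeleton, we have $\beta=V_j+O_\delta(1)$. Here $V_j$ is the convolution of $\mathsf k$ with the corresponding flat dislocation. It is homogeneous of degree $-1$ in the two normal variables, with planar Fourier transform $-i\mathsf N(\xi)(b_j\otimes\omega_j)$.

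The planar Fourier transform of $e^{il\varphi}/|x|$ is $2\pi(-i)^{|l|}e^{il\varphi}/|\xi|$. Parseval's identity on the circle thus gives
$$\int_{S^1}Q_R(V_j)=\psi_R(b_j,\omega_j).$$
By the pointwise bound, the $\delta$-neighbourhood of the skeleton contributes at most $C\delta\log(1/s)+C$. Letting $s\to0$ and then $\delta\to0$ proves (7.2).

Lift $\beta$ to $\mathbb R^n$. By Stokes' theorem, its circulations off the network are signed sums of the $b_j$, so they lie in $\mathcal B$.

**Step 3: stacking.** Apply (7.1) to $M=(R^+-R^-)(I-\nu\otimes\nu)$. Discard zero terms and order the others so that $s_1\le\dots\le s_m\le C\theta$. Let $\beta^i$ be the field of $Z^i$, translated so that its slab is $\{0<x_n<D_i\}$. Put $h_1=0$ and $h_{i+1}=h_i+\varepsilon D_i/s_i$, and define
$$A_\varepsilon(x)=R^-+\sum_is_i\beta^i\Big(\frac{s_i(x-h_i\nu)}\varepsilon\Big)+1_{\{x_n>h_{m+1}\}}(R^+-R^-)\nu\otimes\nu .$$
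The last term is a gradient. Let $S$ be the closed $\varepsilon$-neighbourhood of the rescaled networks. This is an $\varepsilon$-configuration with the required values outside a slab.

In the $i$-th slab, the ordering gives $A_\varepsilon=R^-+s_i(\beta^i+O(1))$. For every $\delta>0$ we have
$$W(R+X)\le Q_R(X)+\delta|X|^2+C_\delta|X|^3 .$$
By (7.2), $s\int_{\text{slab}\cap\{d>s\}}|\beta^i|^3\le C$ for bounded $s$. The core of the $i$-th network has volume at most $C\varepsilon s_i$ per unit area. Choosing $\delta$ small, the total energy per unit area is at most
$$\varepsilon\sum_is_i\Big((1+\eta)\Psi(Z^i)\log\frac1{s_i}+C\Big).$$
Since $s\log(\theta/s)\le\theta$, (7.1) bounds this by $\varepsilon\big((1+\eta)^2\gamma\log\frac1\theta+C\theta\big)$.

It remains to make $C$ uniform. For $(R',\nu')$ near $(R,\nu)$, choose a rotation $O$ near $I$ with $O\nu=\nu'$, and use the fields $\beta^i(O^Tx)O^T$. By (7.2) and the continuity of $Q_R$ and $g_R$, this costs at most one more factor $1+\eta$. Cover $SO(n)\times S^{n-1}$ by finitely many such neighbourhoods and rename $\eta$. ∎

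## 8. Proof of Corollary C

Part 1 follows directly from Theorems A(3) and B.

For part 2, the upper bound is Theorem B, using $\tau\mathbb Z^n\subset\mathcal B_\tau$ when necessary. For the lower bound, a limit field has the prescribed boundary values and is pure jump. On almost every segment normal to the two faces, the sizes of its jumps therefore sum to at least $\theta$. On $[0,2\sqrt n]$, the function $s(1+|\log s|)$ is comparable to the increasing concave function $s\log(6\sqrt n/s)$. Subadditivity and Theorem A(2), integrated over these segments, give the bound.

In part 3 we have $g_R(Z)=\frac\tau{4\pi}|Z|$. So a jump of size $s$ has $\gamma=\tau s/(4\pi\sqrt2)$, whatever its normal. On almost every horizontal segment, the sizes of the jumps sum to at least $2\sqrt2\sin\alpha$.

Fix $\eta\in(0,1)$. If a segment has a jump larger than $\alpha^{1-\eta}$, Theorem A(2) charges it at least $c\alpha^{1-\eta}$, which is much larger than $\alpha|\log\alpha|$. Otherwise Theorem A(3) charges it at least
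$$\big((1-\eta)^2-o(1)\big)\frac\tau{2\pi}\alpha|\log\alpha| .$$
Integrate over the height $2L$, divide by $\tau$, and let $\eta\to0$. This gives the lower bound.

For the upper bound, apply Theorem B with $\tau\mathbb Z^2$ and $\nu=e_1$, for which $\gamma=\tau\sin\alpha/(2\pi)$. The field in Step 3 is locally integrable and its curl is supported in $S$, so it is admissible in the sense of [LL]. ∎
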